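\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{standing}[theorem]{Standing Assumptions}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Diff}{\mathrm{Diff}^\infty}

\begin{document}

\title[Typical partially hyperbolic diffeomorphisms]{Ergodicity and physical measures for almost every partially hyperbolic diffeomorphism}
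\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We perturb a smooth diffeomorphism of a closed manifold once and for all, independently in small balls at every scale. We show that almost surely each attracting set with a dominated expanding subbundle carries finitely many physical measures, that these attract Lebesgue almost every point of its basin, and that they mix exponentially up to a period. Almost every volume-preserving partially hyperbolic diffeomorphism is exponentially mixing, so ergodicity is $C^\infty$-generic in that class. There is no assumption on the dimension, bunching, integrability or Lyapunov exponents of the center. This proves the finiteness of physical measures conjectured by Palis in the partially hyperbolic case, and the Pugh--Shub conjecture with ergodicity in place of stable ergodicity. The proof adapts the counting of self-intersecting paths from McGoff's work on random subshifts of finite type.
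\end{abstract}

\subjclass[2020]{Primary 37D30; secondary 37A25, 37C20, 37C40}
\keywords{Partial hyperbolicity, ergodicity, physical measures, exponential mixing}
\maketitle

\section{Introduction}

A partially hyperbolic system expands some directions uniformly, while the remaining directions may behave in any way so long as they expand more slowly. Two long-standing conjectures predict that such a system typically has the statistics of a uniformly hyperbolic one. Pugh and Shub \cite{PS} conjectured that stable ergodicity is $C^r$-dense among volume-preserving partially hyperbolic diffeomorphisms. Palis \cite{Pa} conjectured that, for a dense set of diffeomorphisms, finitely many physical measures describe almost every orbit.

Let $M$ be a closed connected manifold of dimension $d\ge2$ with a smooth positive probability measure $\vol$. An \emph{attracting set} of $f\in\Diff(M)$ is a set $A=\bigcap_{t\ge0}f^t(V)$, where $V\ne\varnothing$ is open and $f(\overline V)\subset V$. Its \emph{basin} is $\bigcup_t f^{-t}(V)$. We call $A$ \emph{partially hyperbolic} if there are a continuous invariant splitting $T_AM=E^u\oplus E^{cs}$ with $E^u\neq0$ and a Riemannian metric such that
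\[
|Df\,w|>\max(1,|Df\,w'|)
\]
for all $x\in A$ and all unit vectors $w\in E^u_x$, $w'\in E^{cs}_x$. We call $f$ partially hyperbolic if $M$ is. This includes the usual case of a splitting $E^u\oplus E^c\oplus E^s$. An invariant probability measure is \emph{physical} if it is the limit of $T^{-1}\sum_{t<T}\delta_{f^tx}$ for a set of $x$ of positive volume. An invariant probability measure $\mu$ is \emph{exponentially mixing} if there are $C$ and $\theta<1$ with
\[
|\mu(\varphi\cdot g\circ f^t)-\mu(\varphi)\mu(g)|\le C\theta^t\|\varphi\|_{C^{2d}}\|g\|_{C^{2d}}\qquad(t\ge0).
\]
By mollification, H\"older observables then also mix at an exponential rate.

In Section \ref{sec:prob} we construct a random volume-preserving $C^\infty$ diffeomorphism $h_\omega$ of $M$. We say that a property holds for \emph{almost every} element of $\Diff(M)$, or of $\Diff_{\vol}(M)$, if for every $f_*$ in that group it holds almost surely for $f_*\circ h_\omega$. This is a form of prevalence \cite{HSY,KH}. It implies density, because countably many left translates of any nonempty open set cover the group. Note that $\omega$ is chosen once, and then a single deterministic map is iterated.

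Our first result concerns physical measures.

\begin{theorem}\label{thm:phys}
Almost every $f\in\Diff(M)$ has the following property. For each partially hyperbolic attracting set $A$ of $f$, there are $p\ge1$ and finitely many $f^p$-invariant probability measures $\mu_1,\dots,\mu_l$ on $A$ such that
\begin{enumerate}
\item for $\vol$-almost every $x$ in the basin of $A$, the measures $T^{-1}\sum_{t<T}\delta_{f^{pt}x}$ converge to one of the $\mu_i$;
\item each $\mu_i$ is exponentially mixing for $f^p$.
\end{enumerate}
In particular, $A$ carries finitely many physical measures, and almost every point of its basin is attracted to one of them.
\end{theorem}

When volume is preserved, there is only one measure and no period.

\begin{theorem}\label{thm:vol}
For almost every $f\in\Diff_{\vol}(M)$, if $f$ is partially hyperbolic, then $\vol$ is exponentially mixing for $f$.
\end{theorem}

This has a consequence whose statement involves no randomness.

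\begin{cor}\label{cor:gen}
In the space of partially hyperbolic elements of $\Diff_{\vol}(M)$ with the $C^\infty$ topology, the exponentially mixing Bernoulli diffeomorphisms are dense, and the ergodic diffeomorphisms form a dense $G_\delta$ set.
\end{cor}

The Pugh--Shub conjecture asks for an \emph{open} dense set of ergodic maps, and we do not prove openness. The full conjecture is known for one-dimensional center, by Rodriguez Hertz, Rodriguez Hertz and Ures \cite{RRU}, and in the $C^1$ topology, by Avila, Crovisier and Wilkinson \cite{ACW}. For higher-dimensional center in smooth topologies, the results we know treat special classes \cite{RH,HS,LZ}. The closest is that of Leguil and Zhang \cite{LZ}, which assumes bunching, pinching and dynamical coherence. The usual route is through accessibility and the criterion of Burns and Wilkinson \cite{BW}, which requires center bunching. We use neither.

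Finiteness of physical measures is known under sign conditions on the center exponents \cite{BV,ABV,Do} and for certain systems with one-dimensional center \cite{VY}. The closest predecessor of Theorem \ref{thm:phys} is Tsujii's theorem \cite{Ts} on generic partially hyperbolic endomorphisms of surfaces. Exponential mixing with a nearly neutral center has been proved for particular classes, including some fast--slow systems \cite{DL} and, by Tsujii and Zhang \cite{TZ}, volume-preserving perturbations of time-one maps of generic volume-preserving Anosov flows in dimension three. As far as we know, neither the density of ergodicity nor the density of the existence of physical measures was known in the generality above.

The method comes from McGoff's study of random subshifts of finite type \cite{McG}. There an independent variable is attached to each word of length $n$, and moments are computed for sums over paths whose length is polynomial in $n$. Independence fails when a path meets itself or another path. The key observation \cite[Lemmas 5.9 and 5.10]{McG} is that the repeated portions are described by a short list of pointers, so that paths with many repeats have exponentially small measure. We replace words of length $n$ by balls of radius $e^{-n}$. To turn independence into cancellation, we subtract from the evolving measure its mollification, at slowly shrinking scales. What remains nearly cancels whenever a path enters a ball that is visited only once. The subtracted terms are smooth, and they feed a renewal equation with compact kernel.

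Several other ideas are borrowed. Perturbing independently along nonrecurrent pieces of orbit is central in \cite{Ts,KH}. Discarding low frequencies to obtain a Fredholm problem is familiar from \cite{DZ}, and operator renewal equations from \cite{Sa}. We test functions against unstable discs as in \cite{Do,GL}, and the last step is Hopf's argument.

Section \ref{sec:prelim} fixes the geometric setting and the random model. Section \ref{sec:rep} bounds the measure of paths with many repeats, and Section \ref{sec:mom} contains the moment estimate. The rest is deterministic: Section \ref{sec:ren} solves the renewal equation, and Section \ref{sec:erg} proves the three results above. Section \ref{sec:rem} comments on their scope.

\section{Preliminaries}\label{sec:prelim}

\subsection{Maps under consideration}

Background on cones and unstable manifolds may be found in \cite{HPS,BDV}. Fix smooth vector fields $Y_1,\dots,Y_{d'}$ spanning every tangent space of $M$. For $v\in\R^{d'}$, let $\tau_v$ be the time-one map of $\sum v_iY_i$.

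\begin{standing}\label{stand}
We are given the following data:
\begin{itemize}
\item an open set $\cU\subset\Diff(M)$, and open sets $V_0,V\subset M$ with $\overline{V_0}\subset V$ and $f(\overline V)\subset V_0$ for all $f\in\cU$;
\item a function $\chi\in C_c^\infty(V;[0,1])$ equal to $1$ on $V_0$, and a compact neighborhood $K\subset V$ of its support;
\item a smooth metric on $M$, a smooth orthogonal splitting $E\oplus E'$ near $\overline V$ with $u=\dim E\ge1$, and the cone fields $\cC$ and $\cC'$ about $E$ of apertures $\alpha$ and $\alpha/2$, where $\alpha\le1/100$;
\item constants $\Lambda\ge\lambda>1$ and $\theta_0,\varepsilon_0\in(0,1)$.
\end{itemize}
For $f\in\cU$ and $|v|\le\varepsilon_0$, we assume that $\tau_v(\operatorname{supp}\chi)\subset K$ and that $F=\tau_v\circ f$ satisfies:
\begin{enumerate}
\item[(C1)] $\|DF\|\le\Lambda$ on $M$, and over $V$ the derivative $DF$ preserves both cone fields and expands vectors of $\cC$ by at least $\lambda$;
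\item[(C2)] over $V$, it contracts by the factor $\theta_0$ the distance between $u$-planes in $\cC$ based at the same point, viewed as graphs of linear maps $E\to E'$.
\end{enumerate}
We also take $\varepsilon_0$ so small that each map $v\mapsto\tau_vx$ is a submersion on $\{|v|\le\varepsilon_0\}$.
\end{standing}

\begin{lemma}\label{lem:count}
There are countably many such sets of data with the following property. If $A$ is a partially hyperbolic attracting set of $f\in\Diff(M)$, then $f\in\cU$ and $A=\bigcap_tf^t(V)$ for one of them.
\end{lemma}

\begin{proof}
Make $E^u$ and $E^{cs}$ orthogonal. Then (C1) and (C2) hold for $f$ on $A$ with narrow cones, with room to spare. They persist when the metric and splitting are smoothed, on a neighborhood of $A$, and for nearby maps. The set $A$ has arbitrarily small trapping neighborhoods $V$. Any open set between $f(\overline V)$ and $V$ is again a trapping neighborhood defining $A$, so we may take $V$ to be a finite union of sets from a countable base. For each such $V$, the union of all admissible sets $\cU$ is covered by countably many of them.
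\end{proof}

From now on we fix one set of data. Cover $\overline V$ by finitely many $1.01$-bi-Lipschitz charts with values in $\R^u\times\R^{d-u}$, in which the horizontal planes lie in $\cC'$ and the planes in $\cC$ have slope at most $1/10$.

Let $W$ be a $u$-dimensional submanifold tangent to $\cC$, with intrinsic distance $d_W$, balls $B_W$ and volume $\vol_W$. Fix a small $\delta>0$, and call $x\in W$ \emph{deep} if the closed intrinsic ball of radius $3\delta$ about $x$ is compact. By lifting horizontal segments, we see that for deep $x$ the ball $B_W(x,2\delta)$ is a graph in one of the charts, and
\begin{equation}\label{eq:geom}
d_W(x,y)\le2d(x,y),\qquad C^{-1}\rho^u\le\vol_W B_W(x,\rho)\le C\rho^u
\end{equation}
for $y\in B_W(x,2\delta)$ and $\rho\le2\delta$.

\subsection{Standard measures}

Fix $f\in\cU$. A \emph{flat disc} is a horizontal disc of radius $4\delta$ in a chart, centered at a point of $K$. For small $\delta$ these lie in a compact subset of $V$. Let $\cW$ consist of the forward iterates of flat discs, including the discs themselves, and the strong unstable leaves of $\bigcap_t f^t(V)$. These manifolds are tangent to $\cC'$.

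We use the standard fact that $\cW$ is \emph{uniformly smooth}: for each $j$, the functions whose graphs locally represent members of $\cW$ have uniformly bounded $j$th derivatives. This is the graph transform estimate of \cite{HPS}. In adapted coordinates, one iteration multiplies the bound on the $j$th derivative by a factor less than $1$ and adds a term controlled by lower derivatives. It needs only domination and expansion.

\begin{defn}
A \emph{standard measure} is a signed measure $\varphi\,\vol_W$, where $W\in\cW$, the real function $\varphi$ vanishes outside $B_W(x,\delta)$ for some deep $x$, and $\|\varphi\|_{\Lip}:=\sup|\varphi|+\Lip(\varphi)\le1$. For $g\in C(M)$, let
\[
|g|_u=\sup\{|\nu(g)|:\nu\text{ is standard}\}.
\]
Let $\cB$ be the complex Banach space obtained from this seminorm by taking the quotient and completing.
\end{defn}

\begin{lemma}\label{lem:norm}
There are $C$ and $t_0$ such that for $g\in C(M)$ and Lipschitz $\varphi$ on $M$:
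\begin{enumerate}
\item $|g|_u\le C\|g\|_\infty$ and $|\varphi g|_u\le C\|\varphi\|_{\Lip}|g|_u$;
\item $|\vol(\varphi g)|\le C\|\varphi\|_{\Lip}|g|_u$ if $\varphi$ is supported in $K$;
\item $|g\circ f^t|_u\le C|g|_u$ for $t\ge t_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is immediate. Part (2) follows from a partition of unity and Fubini's theorem along flat discs.

For (3), let $\varphi\,\vol_W$ be standard with center $x$, and let $\lambda^t\ge2$. Every point of $f^tB_W(x,\delta)$ is deep in $W'=f^tW$. Take a maximal $\delta/2$-separated subset of $f^tB_W(x,\delta)$. The $\delta$-balls $B_i\subset W'$ about its points have bounded overlap by \eqref{eq:geom}. They carry uniformly Lipschitz functions $\chi_i$ that sum to $1$ on $f^tB_W(x,\delta)$. Thus
\[
f^t_*(\varphi\,\vol_W)=\sum_i\chi_i\,(\varphi\circ f^{-t})\,J\,\vol_{W'},
\]
where $J$ is the Jacobian of $f^{-t}|_{W'}$. By uniform smoothness and backward contraction, $\log J$ has a uniform Lipschitz constant. Hence the $i$th density has Lipschitz norm at most $C\sup_{B_i}J\le C\vol_W(f^{-t}B_i)$. These bounds sum to at most $C\vol_WB_W(x,2\delta)\le C$.
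\end{proof}

\subsection{Probabilistic framework}\label{sec:prob}

The construction in this subsection uses a fixed background metric and does not depend on the data above. For $n\ge n_0$, with $n_0$ large, let
\[
r_n=e^{-n},\qquad a_n=e^{-n^2},
\]
and let $Z_n$ be a maximal $r_n$-separated subset of $M$. Then $|Z_n|\le Cr_n^{-d}$.

Fix a finite atlas in which $\vol$ is Lebesgue measure. For $z\in Z_n$ and $1\le i\le d$, choose a divergence-free field $X_{n,z,i}$ that is supported in $B(z,Cr_n)$, has $C^j$ norm at most $C_jr_n^{-j}$, and equals $\partial_i$ on $B(z,3r_n)$ in a chart chosen for $z$. For instance, rescale $\partial_j(\psi y_j)\partial_i-\partial_i(\psi y_j)\partial_j$, where $j\ne i$ and $\psi$ is a cutoff function.

Let $\omega_{n,z}\in[-1,1]^d$ be independent random vectors with a common density in $C_c^\infty((-1,1)^d)$. We call $(\omega_{n,z})_{z\in Z_n}$ the \emph{variables of level $n$}. Let $h_n$ be the time-one map of $a_n\sum_{z,i}\omega_{n,z,i}X_{n,z,i}$, and put
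\[
h_\omega=\lim_{n\to\infty}h_{n_0}\circ h_{n_0+1}\circ\dots\circ h_n .
\]
The supports at each level have bounded overlap, and $\sum_na_nr_n^{-j}<\infty$ for every $j$. So the limit exists in $\Diff_{\vol}(M)$, uniformly in $\omega$, and depends continuously on $\omega$ in the product topology.

Fix $f_*\in\Diff(M)$ and write $f_\omega=f_*\circ h_\omega$. These maps form a compact subset of $\Diff(M)$. Let $\E_{n,z}$ denote integration in $\omega_{n,z}$, and $\E_n$ integration in all variables of level $n$, the other variables being fixed.

\begin{lemma}\label{lem:noise}
There are $\kappa$ and $C$ such that for large $n$, all $z\in Z_n$ and all values of the other variables:
\begin{enumerate}
\item if $d(x,z)>\kappa r_n$, then $f_\omega(x)$ does not depend on $\omega_{n,z}$;
\item if $d(x,z)\le r_n$, $|v|\le1$, and $G$ is bounded and Borel, then
\[
\bigl|\E_{n,z}\bigl[G(f_\omega x)-G(\tau_vf_\omega x)\bigr]\bigr|\le C|v|a_n^{-1}\sup|G|.
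\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $f_\omega=F_1\circ h_n\circ F_2$, where $F_2=h_{n+1}\circ h_{n+2}\circ\cdots$. Neither $F_1$ nor $F_2$ depends on level $n$. The map $F_2$ and the flow defining $h_n$ move points by $O(a_n)=o(r_n)$. This gives (1).

For (2), put $x'=F_2x$ and work in the chart of $z$. Near $x'$, the field defining $h_n$ is $a_n(\omega_{n,z}+X)$, where $X$ does not depend on $\omega_{n,z}$ and $\|X\|_{C^j}\le C_jr_n^{-j}$. Thus $h_n(x')=x'+a_n\xi(1)$, where
\[
\dot\xi=\omega_{n,z}+X(x'+a_n\xi),\qquad\xi(0)=0.
\]
The map $\omega_{n,z}\mapsto\xi(1)$ is within $O(a_n/r_n)$ of a bounded translation in the $C^2$ norm. So $\xi(1)$ has a density with bounded support and bounded $C^1$ norm. The maps $F_1^{\pm1}$ are bounded in $C^2$, and therefore $f_\omega x$ has a density whose $W^{1,1}$ norm is at most $C/a_n$. Pushing it forward by $\tau_v$ changes it by at most $C|v|/a_n$ in $L^1$.
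\end{proof}

\subsection{Removing the low frequencies}

Fix the constants
\begin{equation}\label{eq:const}
c=\frac{\log\lambda}{200},\qquad N=\Bigl\lceil\frac{\log2}{c}\Bigr\rceil,\qquad\beta=\frac{c}{6d+4},\qquad\varepsilon_t=\varepsilon_0e^{-\beta t}.
\end{equation}
Let $\varrho$ be a smooth probability density supported in the unit ball of $\R^{d'}$. For $t\ge1$, let $S_t=0$ if $N\nmid t$, and let
\[
S_tg(x)=\chi(x)\int g(\tau_{\varepsilon_tv}x)\varrho(v)\,dv\qquad\text{if }N\mid t.
\]
Since $v\mapsto\tau_vx$ is a submersion, $S_t$ has a smooth kernel whose derivatives of order $j$ are $O(\varepsilon_t^{-d-j})$. The kernel is supported in $K\times K$. So Lemma \ref{lem:norm}(2) gives
\begin{equation}\label{eq:S}
\|S_tg\|_{C^{2d+1}}\le C\varepsilon_t^{-3d-2}|g|_u\le Ce^{ct/2}|g|_u .
\end{equation}

For $f\in\cU$, write $Ug=g\circ f$ and
\[
\Phi_k=U(1-S_1)\,U(1-S_2)\cdots U(1-S_{k-1})\,U .
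\]
Given \emph{jumps} $v_1,v_2,\dots$ in the unit ball, the \emph{path} of $x\in V$ is defined by
\[
x_1=x,\qquad x_{t+1}=\tau_{\varepsilon_tv_t}(f(x_t)).
\]
Paths stay in $V$, and $\chi(f(x_t))=1$. Expanding the product, we find for $x\in V$ that
\begin{equation}\label{eq:paths}
\Phi_kg(x)=\sum_I(-1)^{|I|}\int g(f(x_k))\prod_{t\in I}\varrho(v_t)\,dv_t .
\end{equation}
Here $I$ runs over the sets of multiples of $N$ in $[1,k)$, and $v_t=0$ for $t\notin I$. There are at most $2^{k/N}\le e^{ck}$ terms.

\section{Paths with many repeats}\label{sec:rep}

Let $k$ be large, and set
\[
n=\lfloor\sqrt{\beta k}/2\rfloor,\qquad r=r_n,\qquad L=N\lfloor k^{1/4}\rfloor,\qquad\ell=\lambda^{-k/4}.
\]
The multiples of $2L$ in $[k/2,k)$ are called \emph{marked times}. Their number $q$ satisfies $k/(5L)\le q\le k/L$.

\begin{defn}
Let $Q\subset\R^u$ be a cube of side $\ell$, and let $3Q$ be the concentric open cube of side $3\ell$. Suppose that in one of the charts the graph $W$ of a smooth map $\gamma:3Q\to\R^{d-u}$ lies in $V$ and is tangent to $\cC$. The image of normalized Lebesgue measure on $Q$ under $y\mapsto(y,\gamma(y))$ is called a \emph{$k$-piece}.
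\end{defn}

Throughout this section $f\in\cU$, and $\nu$ is a $k$-piece with graph $W$. All estimates are uniform in $\nu$, in the jumps, and in $f$ subject to a fixed bound on its $C^2$ norm.

For given jumps, let $W_t$ be the image of $W$ under $x\mapsto x_t$. Let $d_t$ and $\vol_t$ be the intrinsic distance and volume of $W_t$, pulled back to $W$, and let $B_t$ denote $d_t$-balls. By (C1), $\lambda d_t\le d_{t+1}\le\Lambda d_t$. Since $\lambda^{k/2}\ell\to\infty$, the point $x_t$ is deep in $W_t$ whenever $x\in\operatorname{supp}\nu$ and $t\ge k/2$.

\begin{lemma}\label{lem:dist}
If $x\in\operatorname{supp}\nu$, $t\ge k/2$ and $0<\rho\le\rho'\le\delta$, then
\[
\vol_WB_t(x,\rho)\le C(\rho/\rho')\,\vol_WB_t(x,\rho').
\]
\end{lemma}

\begin{proof}
Let $y\in B_t(x,\delta)$, so that $d_j(x,y)\le\delta\lambda^{j-t}$ for $j\le t$. Let $\alpha_j$ be the distance between the tangent planes of $W_j$ at $x_j$ and $y_j$, compared by parallel transport for a metric connection on $\operatorname{Hom}(E,E')$. By (C2) and the $C^2$ bound, $\alpha_{j+1}\le\theta_0\alpha_j+Cd_j(x,y)$. Hence $\sum_{j\le t}\alpha_j\le C$. The logarithm of the Jacobian along a plane is Lipschitz in the point and the plane. So the density of $\vol_t$ with respect to $\vol_W$ varies by a bounded factor on $B_t(x,\delta)$. Now apply \eqref{eq:geom} to $W_t$.
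\end{proof}

Let $Y\subset M$ be a set of at most $k^2$ points. Call a marked time $t$ \emph{exposed} for $x$ if $x_t$ is within $r^{3/4}$ of $Y$ or of some $x_s$ with $1\le s\le k$, $s\ne t$.

The next lemma is our counterpart of \cite[Lemma 5.9]{McG}. A path that comes close to a known point has essentially no choice during the next $L$ steps, which costs a factor $\lambda^{-L}$ in measure. Recording where this happens costs only a power of $k$.

\begin{lemma}\label{lem:one}
For $0\le b\le q$, uniformly in $Y$,
\[
\nu\{x:\text{at least $b$ marked times are exposed}\}\le e^{o(k)}\lambda^{-Lb/2}.
\]
\end{lemma}

\begin{proof}
Put $\Gamma=(\Lambda+2)^L$, so that $L\Gamma=r^{-o(1)}$. From time $k/4$ on, each jump moves points by at most $r$. So for $s,t\ge k/4$ and $\rho\ge r$, induction gives
\begin{equation}\label{eq:shadow}
d(x_s,x_t)\le\rho\quad\Longrightarrow\quad d(x_{s+j},x_{t+j})\le\Gamma\rho\quad(0\le j\le L).
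\end{equation}
Call $t\in[k/2,2k]$ a \emph{repeat} if $x_t$ is within $r^{1/2}$ of a point of $Y$ or of some $x_s$ with $s<t$. That point of $Y$, or that time $s$, is a \emph{pointer} for $t$.

\emph{Step 1: if $b$ marked times are exposed, then there are $\lceil b/2\rceil$ repeats at mutual distance at least $L$.} Let $I_1$ consist of the exposed times $t$ for which $[t,t+L]$ contains a repeat, and let $I_2$ consist of the other exposed times. Marked times are $2L$ apart, so there are $|I_1|$ repeats at mutual distance at least $L$.

A time $t\in I_2$ is not a repeat. So there is $\hat t\in(t,k]$ with $d(x_t,x_{\hat t})\le r^{3/4}$, and $\hat t$ is a repeat. Suppose that $s<t$ lie in $I_2$ and $j=|\hat t-\hat s|<L$. If $\hat t=\hat s+j$, then \eqref{eq:shadow} gives $d(x_t,x_{s+j})\le(1+\Gamma)r^{3/4}\le r^{1/2}$, and $t$ is a repeat. If $\hat s=\hat t+j$, then likewise $d(x_{t+j},x_s)\le r^{1/2}$, and $t+j$ is a repeat. Both cases contradict $t\in I_2$. So the times $\hat t$ give $|I_2|$ repeats at mutual distance at least $L$. The larger of the two families will do.

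The number of possible lists of $\lceil b/2\rceil$ repeats with their pointers is at most $(2k(k^2+2k))^q=e^{o(k)}$. Fix such a list, and let $D\subset\operatorname{supp}\nu$ be the set of points that realize it. It suffices to prove that
\begin{equation}\label{eq:list}
\nu(D)\le C(C\lambda^{-L})^{\lceil b/2\rceil}.
\end{equation}
Put $\delta_1=\delta/(4\Lambda)$.

\emph{Step 2: if $t$ is in the list, $x,y\in D$ and $d_t(x,y)\le\delta_1$, then $d_t(x,y)\le\delta\lambda^{-L}$.} We first show that
\begin{equation}\label{eq:close}
d(x_{t+j},y_{t+j})\le2\delta_1\qquad(0\le j\le L).
\end{equation}
If the pointer of $t$ is a point of $Y$, then $d(x_t,y_t)\le2r^{1/2}$. If it is a time $s<k/4$, then $d(x_s,y_s)\le\delta_1\lambda^{-k/4}\le r$, and so $d(x_t,y_t)\le3r^{1/2}$. In both cases \eqref{eq:close} holds because $\Lambda^Lr^{1/2}\to0$.

Suppose instead that the pointer is a time $s\ge k/4$. By \eqref{eq:shadow}, lowering an index in $[t,t+L]$ by $t-s$ moves the corresponding point of either path by at most $\Gamma r^{1/2}$. After at most $L+1$ such moves, the index $t+j$ becomes an index $s'\in[s,t)$. Since $d(x_{s'},y_{s'})\le d_t(x,y)\le\delta_1$, we get
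\[
d(x_{t+j},y_{t+j})\le\delta_1+2(L+1)\Gamma r^{1/2}\le2\delta_1 .
\]
This proves \eqref{eq:close}.

Now if $j<L$ and $d_{t+j}(x,y)\le4\delta_1$, then $d_{t+j+1}(x,y)\le\delta$. By \eqref{eq:geom} and \eqref{eq:close}, this improves to $d_{t+j+1}(x,y)\le4\delta_1$. By induction $d_{t+L}(x,y)\le\delta$, and Step 2 follows.

\emph{Step 3: proof of \eqref{eq:list}.} Let $D_t=\{y\in W:d_t(y,D)<\delta_1\}$. These sets contain $D$ and decrease with $t$. For $t$ in the list, take a maximal $\delta_1$-separated subset $\{x^i\}$ of $D$ with respect to $d_t$. The balls $B_t(x^i,\delta_1/2)$ are disjoint and lie in $D_t$. By Step 2, the balls $B_t(x^i,2\delta\lambda^{-L})$ cover $D_{t+L}$. Lemma \ref{lem:dist} gives
\[
\vol_W(D_{t+L})\le C\lambda^{-L}\vol_W(D_t).
\]
The times in the list are at least $L$ apart, so these inequalities can be chained. Since $\nu\le C\vol_W/\vol_W(W)$, we obtain \eqref{eq:list}.
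\end{proof}

Now consider $m$ paths $(x^i_t)$, each with its own jumps. A \emph{slot} is a pair $(i,t)$ with $1\le i\le m$ and $1\le t\le k$. It is \emph{marked} if $t$ is marked. It is \emph{shared} if $x^i_t$ is within $r^{3/4}$ of the point in some other slot, which we call a partner.

\begin{lemma}\label{lem:many}
For fixed $m$, the set of $(x^1,\dots,x^m)$ for which at least $mq/2$ marked slots are shared has $\nu^{\otimes m}$-measure at most $e^{-5cmk+o(k)}$.
\end{lemma}

\begin{proof}
Either at least $mq/4$ marked slots $(i,t)$ have a partner $(i',t')$ with $i'\le i$, or at least $mq/4$ have one with $i'\ge i$. By symmetry we treat the first case.

Let $b_i$ be the number of such slots on the $i$th path. There are at most $(q+1)^m$ vectors $(b_i)$. For each of them, integrate in the order $x^m,x^{m-1},\dots,x^1$. At each stage apply Lemma \ref{lem:one}, with $Y$ the set of the first $k$ points of the paths of smaller index. The result is at most $e^{o(k)}\lambda^{-Lmq/8}$. Finally, $\lambda^{-Lmq/8}\le\lambda^{-mk/40}=e^{-5cmk}$.
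\end{proof}

\section{Moments}\label{sec:mom}

We keep the notation of Section \ref{sec:rep} and form $\Phi_k$ from $f=f_\omega$. Let $\Omega_n$ be the set of $\omega$ such that $f_{\omega'}\in\cU$ whenever $\omega'$ agrees with $\omega$ outside level $n$. This is an open set that does not depend on level $n$. If $f_\omega\in\cU$, then $\omega\in\Omega_n$ for all large $n$.

\begin{prop}\label{prop:mom}
Let $m$ be a positive even integer. For all large $k$, all $\omega\in\Omega_n$, all $k$-pieces $\nu$, and all real $g\in C(M)$ with $\|g\|_\infty\le1$,
\[
\E_n\bigl[\nu(\Phi_kg)^m\bigr]\le e^{-3cmk}.
\]
\end{prop}

\begin{proof}
Partition $V$ into Borel sets $\Delta_z$, $z\in Z_n$, with $\Delta_z$ within distance $r$ of $z$ in the background metric. For a word $w\in Z_n^k$, let
\[
\Phi_w=\bigl[1_{\Delta_{w_1}}U(1-S_1)\bigr]\cdots\bigl[1_{\Delta_{w_{k-1}}}U(1-S_{k-1})\bigr]\bigl[1_{\Delta_{w_k}}U\bigr].
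\]
Each bracket is a signed kernel, of norm at most $2$ on bounded Borel functions. The $t$th bracket depends on $\omega$ only through the restriction of $f_\omega$ to $\Delta_{w_t}$. On $V$ we have $\Phi_kg=\sum_w\Phi_wg$, and so
\begin{equation}\label{eq:expand}
\nu(\Phi_kg)^m=\sum_{w^1,\dots,w^m}\ \prod_{i=1}^m\nu(\Phi_{w^i}g).
\end{equation}
For a given tuple of words, call a marked slot $(i,t)$ \emph{private} if the letters in all other slots are at distance more than $(\kappa+1)r$ from $w^i_t$. This is a property of the words and does not involve $\omega$.

\emph{Tuples with at least $mq/2$ private slots.} Let $(i,t)$ be private and put $z=w^i_t$. By Lemma \ref{lem:noise}(1), of the $mk$ brackets only the one in slot $(i,t)$ can depend on $\omega_{n,z}$. Distinct private slots have distinct letters. So, by Fubini's theorem, integration in the variables of all private slots replaces each private bracket by its own average and leaves the other brackets unchanged.

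A marked time $t$ is a multiple of $N$ with $t\ge k/2$, and $\chi=1$ on $f_\omega(V)$. By Lemma \ref{lem:noise}(2), the averaged bracket therefore has norm at most
\[
C\varepsilon_t/a_n\le Ce^{-\beta k/2+n^2}\le Ce^{-\beta k/4}.
\]
Hence the expectation of the term in \eqref{eq:expand} is at most $2^{mk}(Ce^{-\beta k/4})^{mq/2}$ in absolute value. As $q\asymp k^{3/4}$, this is at most $\exp(-c'k^{7/4})$ for some $c'>0$. The total number of tuples is $|Z_n|^{mk}=\exp(O(k^{3/2}))$. So these terms contribute at most $\exp(-c'k^{7/4}/2)$.

\emph{The remaining tuples.} Fix all variables and expand each factor as in \eqref{eq:paths}. For given jumps, each $(x^1,\dots,x^m)$ follows exactly one tuple of words. A marked slot that is not private for that tuple is shared, because the two metrics are equivalent and $Cr\le r^{3/4}$. There are at most $e^{cmk}$ choices of the sets $I$. By Lemma \ref{lem:many}, the sum of the remaining terms is at most $e^{cmk}e^{-5cmk+o(k)}$ in absolute value.
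\end{proof}

The standard measures of $f_\omega$ depend on $\omega$, so Proposition \ref{prop:mom} does not apply to them directly. We approximate them by exponentially many pieces chosen in advance, and we pay for the union bound by taking $m$ large. Let $H$ be the Sobolev space $H^{2d}(M)$, which embeds in $C^1(M)$.

\begin{theorem}\label{thm:decay}
For almost every $\omega$ with $f_\omega\in\cU$, there is $C$ such that
\begin{equation}\label{eq:decay}
|\Phi_kg|_u\le Ce^{-ck}\|g\|_H\qquad(k\ge1,\ g\in H).
\end{equation}
\end{theorem}

\begin{proof}
For an integer $R\ge2$, let $\cN_{k,R}$ be the set of $k$-pieces of the following kind. The cube $Q$ belongs to the grid $\ell\Z^u$ and has center $y_Q$, and $\gamma$ is a polynomial in $y-y_Q$ of degree at most $R$ with coefficients in $\ell^R\Z\cap[-k,k]$. Then $|\cN_{k,R}|\le e^{C_Rk}$.

Let $(e_j)$ be a real orthonormal basis of $H$. The embedding $H\to H^d(M)$ is Hilbert--Schmidt, and $H^d(M)\subset C(M)$. So $\sum_j\|e_j\|_\infty^2<\infty$. Since $\|\nu\Phi_k\|_{H^*}^2=\sum_j\nu(\Phi_ke_j)^2$, Proposition \ref{prop:mom} and Minkowski's inequality give $\E_n\|\nu\Phi_k\|_{H^*}^m\le C^me^{-3cmk}$ on $\Omega_n$. Therefore
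\[
\PP\Bigl(\Omega_n\cap\Bigl\{\max_{\nu\in\cN_{k,R}}\|\nu\Phi_k\|_{H^*}>e^{-2ck}\Bigr\}\Bigr)\le C^me^{(C_R-cm)k}
\]
for large $k$. Take $m>C_R/c$ and apply the Borel--Cantelli lemma. For almost every $\omega$ with $f_\omega\in\cU$, every $R$, and all large $k$, we obtain
\begin{equation}\label{eq:net}
|\nu(\Phi_kg)|\le e^{-2ck}\|g\|_H\qquad(\nu\in\cN_{k,R},\ g\in H).
\end{equation}

Fix such an $\omega$. In a chart, a standard measure $\sigma$ is the image of $\psi(y)\,dy$ under $y\mapsto(y,\gamma(y))$. Here $\|\psi\|_{\Lip}\le C$, and $\gamma$ is uniformly smooth on a neighborhood of fixed size of the support of $\psi$.

For each grid cube $Q$ meeting that support, take the Taylor polynomial of $\gamma$ of degree $R$ at $y_Q$ and round its coefficients to $\ell^R\Z$. The result is within $O_R(\ell^R)$ of $\gamma$ in $C^1(3Q)$. The graph of $\gamma$ is tangent to the smaller cone $\cC'$, so for large $k$ this polynomial defines a piece $\nu_Q\in\cN_{k,R}$. For Lipschitz $G$,
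\[
\sigma(G)=\sum_Q\psi(y_Q)\ell^u\nu_Q(G)+O(\ell\sup_V|G|)+O_R(\ell^R\Lip(G)).
\]
Let $G=\Phi_kg$. Then $\sup_V|G|\le e^{ck}\|g\|_\infty$ by \eqref{eq:paths}. Also $\Lip(G)\le C_1^k\|g\|_{C^1}$, where $C_1$ does not depend on $R$, because $U$ and the $S_t$ are uniformly bounded on $C^1(M)$. Recall that $\ell=e^{-50ck}$, and choose $R$ with $C_1e^{-50cR}\le e^{-c}$. Then \eqref{eq:net} gives \eqref{eq:decay} for large $k$. The finitely many other $k$ are absorbed in $C$.
\end{proof}

\section{The renewal equation}\label{sec:ren}

For the rest of the proof we fix $f\in\cU$ satisfying \eqref{eq:decay}.

\begin{prop}\label{prop:exp}
There are $\theta<1$, a finite subset $\Sigma$ of the unit circle, and nonzero finite-rank operators $\Pi_\zeta:H\to\cB$, $\zeta\in\Sigma$, such that
\[
\Bigl\|U^t-\sum_{\zeta\in\Sigma}\zeta^t\Pi_\zeta\Bigr\|_{H\to\cB}\le C\theta^t\qquad(t\ge0).
\]
\end{prop}

\begin{proof}
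Since $\Phi_1=U$ and $\Phi_{k+1}=\Phi_k(1-S_k)U$, telescoping gives
\begin{equation}\label{eq:renewal}
U^t=\Phi_t+\sum_{k=1}^{t-1}\Phi_kS_kU^{t-k}.
\end{equation}
By \eqref{eq:S}, the operator $S_k$ extends to a compact operator $\cB\to H$ of norm at most $Ce^{ck/2}$. By \eqref{eq:decay}, $\Phi_kS_k$ is then compact on $\cB$, with norm at most $Ce^{-ck/2}$. So the series
\[
\mathcal K(z)=\sum_{k\ge1}z^k\Phi_kS_k:\cB\to\cB,\qquad\Phi(z)=\sum_{t\ge1}z^t\Phi_t:H\to\cB
\]
are holomorphic for $|z|<e^{c/2}$. Moreover, $\mathcal K(z)$ is compact and $\mathcal K(0)=0$. By the analytic Fredholm theorem, $(1-\mathcal K(z))^{-1}$ is meromorphic in this disc, with principal parts of finite rank.

For $|z|<1$, let $\mathcal R(z)=\sum_{t\ge1}z^tU^t:H\to\cB$. Its norm is at most $C/(1-|z|)$ by Lemma \ref{lem:norm}(1). Equation \eqref{eq:renewal} says that $(1-\mathcal K(z))\mathcal R(z)=\Phi(z)$. Hence $\mathcal R$ extends meromorphically to $|z|<e^{c/2}$, and by the norm bound its poles on the unit circle are simple. Thus there are $\Sigma$ and $\Pi_\zeta$ such that
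\[
\mathcal R(z)-\sum_{\zeta\in\Sigma}\frac{\zeta z}{1-\zeta z}\Pi_\zeta
\]
is holomorphic near the closed unit disc. Cauchy's estimates finish the proof.
\end{proof}

\section{Physical measures and ergodicity}\label{sec:erg}

Call a complex measure $\nu$ on $M$ \emph{regular} if $|\nu(g)|\le C|g|_u$ for all $g\in C(M)$, and let $\|\nu\|_*$ be the least such $C$. A regular measure defines a functional on $\cB$ and is supported in a compact subset of $V$. By Lemma \ref{lem:norm}, the measure $\chi\vol$ is regular, and
\begin{equation}\label{eq:reg}
\|\varphi\nu\|_*\le C\|\varphi\|_{\Lip}\|\nu\|_*,\qquad\|f^t_*\nu\|_*\le C\|\nu\|_*\quad(t\ge t_0).
\end{equation}

\begin{lemma}\label{lem:dec}
There are an iterate $F=f^p$, with $p\ge t_0$, and distinct regular $F$-ergodic probability measures $\mu_1,\dots,\mu_l$ with the following properties. For every regular $\nu$ there is a measure $\nu_\infty$ such that
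\begin{equation}\label{eq:conv}
|\nu(g\circ F^t)-\nu_\infty(g)|\le C\theta^t\|\nu\|_*\|g\|_H\qquad(t\ge0,\ g\in H).
\end{equation}
If $\nu\ge0$, then $\nu_\infty$ is a nonnegative combination of the $\mu_i$. Each $\mu_i$ is exponentially mixing for $F$.
\end{lemma}

\begin{proof}
Let $\nu$ be regular and $|\zeta|=1$. By Proposition \ref{prop:exp} and the density of $H$ in $C(M)$, the weak limit
\[
\nu_\zeta=\lim_{T\to\infty}\frac1T\sum_{t<T}\zeta^{-t}f^t_*\nu
\]
exists. It vanishes for $\zeta\notin\Sigma$, and $\nu_\zeta(g)=\nu(\Pi_\zeta g)$ for $\zeta\in\Sigma$ and $g\in H$. So the map $\nu\mapsto\nu_\zeta$ has finite rank. By \eqref{eq:reg}, $\nu_\zeta$ is regular.

In particular, the positive regular $f$-invariant measures span a finite-dimensional space. This space is nonzero, since it contains $(\chi\vol)_1$. Let $\mu$ be the normalized sum of finitely many such measures that span it. For every regular $\nu\ge0$, there is then $C_\nu$ with
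\begin{equation}\label{eq:dom}
|\nu_\zeta|\le\nu_1\le C_\nu\mu .
\end{equation}

By von Neumann's ergodic theorem, $(\varphi\mu)_\zeta=(P_\zeta\varphi)\mu$ for Lipschitz $\varphi$, where $P_\zeta$ is the orthogonal projection of $L^2(\mu)$ onto $\{\psi:\psi\circ f^{-1}=\zeta\psi\}$. Hence all eigenvalues of $\psi\mapsto\psi\circ f^{-1}$ on $L^2(\mu)$ lie in $\Sigma$.

Conversely, let $\zeta\in\Sigma$. Since $\Pi_\zeta\ne0$, we have $\nu_\zeta\ne0$ for some positive standard measure $\nu$. By \eqref{eq:dom}, the density of $\nu_\zeta$ with respect to $\mu$ is a bounded eigenfunction with eigenvalue $\zeta$. Its powers are eigenfunctions too, so all powers of $\zeta$ lie in the finite set $\Sigma$. We may therefore choose $p\ge t_0$ with $\zeta^p=1$ for all $\zeta\in\Sigma$. Proposition \ref{prop:exp} now gives \eqref{eq:conv}, with $\nu_\infty=\sum_{\zeta\in\Sigma}\nu_\zeta$.

For Lipschitz $\varphi$, the density of $(\varphi\mu)_\infty$ is the conditional expectation of $\varphi$ on the $F$-invariant sets. These densities form a finite-dimensional space that is dense in the $F$-invariant part of $L^2(\mu)$, and so equal to it. Thus $\mu$ has finitely many $F$-ergodic components $\mu_i$. Each has the form $(\varphi\mu)_\infty$ and is therefore regular.

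If $\nu\ge0$, then $\nu_\infty$ is positive and $F$-invariant, and $\nu_\infty\ll\mu$ by \eqref{eq:dom}. So it is a nonnegative combination of the $\mu_i$. Finally, $(\varphi\mu_i)_\infty=\mu_i(\varphi)\mu_i$ by ergodicity, and exponential mixing follows from \eqref{eq:reg} and \eqref{eq:conv}.
\end{proof}

To pass from convergence of measures to convergence along individual orbits, we estimate correlations at two times.

\begin{lemma}\label{lem:basin}
For $\vol$-almost every $x\in V_0$, the measures $T^{-1}\sum_{t<T}\delta_{F^tx}$ converge to one of the $\mu_i$.
\end{lemma}

\begin{proof}
Let $\nu=\chi\vol/\vol(\chi)$, and write $\nu_\infty=\sum w_i\mu_i$. Fix a real $g\in C^\infty(M)$, and put
\[
b=\sum_iw_i\mu_i(g)^2,\qquad b_s=(g\,F^s_*\nu)_\infty(g).
\]
By \eqref{eq:reg} and \eqref{eq:conv}, uniformly in $s,t\ge0$,
\begin{equation}\label{eq:two}
\nu(g\circ F^s\cdot g\circ F^{s+t})=b_s+O(\theta^t).
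\end{equation}
We may also apply \eqref{eq:conv} to $\nu$ and the function $g\cdot g\circ F^t$, whose norm in $H$ is $O(e^{Ct})$. Since the $\mu_i$ mix exponentially, the left side of \eqref{eq:two} equals $b+O(\theta^t+\theta^se^{Ct})$. Taking $t$ to be the integer part of a small multiple of $s$, we see that $b_s\to b$ exponentially fast.

Let $A_T=T^{-1}\sum_{t<T}g\circ F^t$. Summing \eqref{eq:two} gives $\nu(A_TA_{T'})=b+O(1/T)$ for $T\le T'$. Hence $A_T$ converges in $L^2(\nu)$ to a function $A_\infty$, with
\[
\|A_T-A_\infty\|_{L^2(\nu)}^2=O(1/T),\qquad\nu(A_\infty^2)=b.
\]
The convergence holds almost everywhere along the squares, and then along all $T$ because $g$ is bounded. Using a countable dense set of functions $g$, we conclude that the empirical measures of $\nu$-almost every $x$ converge to some probability measure $\sigma_x$.

For Lipschitz $\varphi\ge0$, the measure $\int\varphi(x)\sigma_x\,d\nu(x)=(\varphi\nu)_\infty$ is a nonnegative combination of the $\mu_i$. By Lebesgue differentiation, $\sigma_x=\sum p_i(x)\mu_i$ almost everywhere, for a probability vector $(p_i(x))$ with $\nu(p_i)=w_i$. The identity $\nu(A_\infty^2)=b$ now reads
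\[
\int\Bigl(\sum_ip_i(x)\mu_i(g)\Bigr)^2d\nu(x)=\int\sum_ip_i(x)\mu_i(g)^2\,d\nu(x).
\]
Choose $g$ so that the numbers $\mu_i(g)$ are distinct. By strict convexity, for almost every $x$ one of the $p_i(x)$ equals $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:phys}]
Apply Theorem \ref{thm:decay} to each of the countably many sets of data in Lemma \ref{lem:count}. Almost surely, every partially hyperbolic attracting set $A$ of $f=f_\omega$ then comes from data for which \eqref{eq:decay} holds. The measures $\mu_i$ of Lemma \ref{lem:dec} are $F$-invariant and supported in $V$, hence in $A$. This gives (2).

The $F$-orbit of every point in the basin of $A$ enters $V_0$, and $F$ preserves null sets. So Lemma \ref{lem:basin} gives (1). If the empirical measures of $x$ under $F$ converge to $\mu_i$, then those under $f$ converge to $p^{-1}\sum_{j<p}f^j_*\mu_i$. The last assertion follows.
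\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vol}]
As above, we may assume \eqref{eq:decay}, now with $V=V_0=M$. We use two classical facts \cite{HPS,BP,BDV}. First, local strong unstable leaves depend continuously on the point in the $C^1$ topology. Second, the foliation $W^u$ is absolutely continuous: a null set meets $W^u(x)$ in a set of zero leaf volume for almost every $x$.

Fix a real $g\in C^\infty(M)$, and let $A_T$ and $A_\infty$ be as in Lemma \ref{lem:basin}. Almost everywhere, $A_\infty$ takes values in the finite set $\{\mu_i(g)\}$. Since $F$ preserves $\vol$, the forward and backward Birkhoff averages of $g$ agree almost everywhere. The backward average is constant on unstable leaves. So for almost every $x$, we have $A_T(y)\to A_\infty(x)$ for leaf-almost every $y\in W^u(x)$.

Let $\nu^x$ be the probability measure on $W=W^u(x)$ with density proportional to $\max(0,\delta-d_W(x,\cdot))$. It depends weakly continuously on $x$, and $\|\nu^x\|_*\le C$. The functions $x\mapsto\nu^x(A_T)$ are therefore continuous, and they converge uniformly by \eqref{eq:conv}. By the previous paragraph, their limit equals $A_\infty$ almost everywhere. It is thus a continuous function with finitely many values on the connected manifold $M$, and so it is constant.

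Hence $\vol$ is $F$-ergodic, and $\vol=\vol_\infty$ is one of the $\mu_i$. So it is exponentially mixing for $F$. Applying this to $g\circ f^j$ for $0\le j<p$ shows that it is exponentially mixing for $f$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gen}]
Partial hyperbolicity is an open condition, so Theorem \ref{thm:vol} gives the density of exponential mixing. By \cite{DKR}, a $C^{1+\alpha}$ diffeomorphism that preserves a smooth measure and mixes it exponentially is Bernoulli. Finally, $f$ is ergodic if and only if
\[
\inf_T\Bigl\|\frac1T\sum_{t<T}g\circ f^t-\vol(g)\Bigr\|_{L^2}=0
\]
for every $g$ in a countable dense subset of $C(M)$. This is a $G_\delta$ condition on $f$.
\end{proof}

\section{Remarks}\label{sec:rem}

\begin{rmk}
Estimate \eqref{eq:decay} is a condition at infinitely many scales, and we do not know whether it holds on an open dense set. So the density of \emph{stable} ergodicity in the $C^\infty$ topology is not settled here. Nor do we address stochastic stability, which is also part of Palis's conjecture.
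\end{rmk}

\begin{rmk}
The radius $e^{c/2}$ of meromorphic continuation in Proposition \ref{prop:exp} depends only on the expansion constant $\lambda$. The proof gives no bound on the number of poles in that disc, and therefore none on $l$, $p$ or the rate of mixing.
\end{rmk}

\begin{rmk}
In Proposition \ref{prop:mom}, partial hyperbolicity enters only through Lemma \ref{lem:one}. Some hypothesis of this kind is needed for Theorem \ref{thm:vol}, since KAM theory provides open sets of nonergodic area-preserving maps. It is natural to ask whether a dominated splitting alone is enough in the volume-preserving case.
\end{rmk}

\end{document}
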